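# Exact Optimal Transport in Strongly Polynomial Almost-Quadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Given two discrete distributions on $n$ points in total and a cost for every pair of points, the optimal transport (OT) problem asks for the cheapest way to move one distribution onto the other. When both masses and costs are arbitrary real numbers, the best running time known has been the $O(n^3\log n)$ of Orlin's 1988 algorithm. We present a strongly polynomial Las Vegas algorithm with the following guarantees.

1. *Exact discrete OT:* For arbitrary real masses and costs, it computes an optimal transport plan in $n^{2+o(1)}$ expected time, which is almost linear in the size of the cost matrix.
2. *Exact minimum-cost flow:* For a network with $n$ vertices, $m$ arcs of which $m'$ have finite capacity, and arbitrary real data, it computes an optimal flow in $n(n+m')^{1+o(1)}$ expected time. Orlin's bound is $\tilde O(m(n+m'))$.

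## 1 Introduction

Discrete optimal transport is one of the oldest linear programs, and it is now a standard way to compare probability distributions. Its data are often not small integers: masses may be integrals of a density, and costs may be Euclidean distances. This paper asks how fast the problem can be solved exactly, in time that does not depend on the numbers.

Let $G=(V,E)$ be a directed graph with $n$ vertices and $m$ arcs. Each arc $e$ has a cost $c_e\in\mathbb R$ and a capacity $w_e\in(0,\infty]$, and each vertex $v$ has a demand $b_v\in\mathbb R$. A flow $f$ is *feasible* if $0\le f\le w$ and its net inflow at every $v$ is $b_v$. The *minimum-cost flow* problem asks for a feasible flow minimizing $\sum_e c_ef_e$. *Discrete OT* is the case of a complete bipartite graph with infinite capacities.

We assume that an optimal flow exists. We also assume that no two uncapacitated arcs have the same tail and head, since only the cheapest matters. Let $m'$ be the number of arcs of finite capacity. Time is the number of arithmetic operations and comparisons. An algorithm is *strongly polynomial* if this number is polynomial in $n$ and $m$ and, on rational input, all intermediate numbers have polynomial size.

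**Related work.** Edmonds and Karp [10] introduced scaling for minimum-cost flow and asked for a strongly polynomial algorithm. Tardos [18] gave the first one. After several improvements, including that of Galil and Tardos [11], Orlin [16] obtained the bound $O((n+m')(m+n\log n)\log n)$. To our knowledge, no polynomial improvement for general real data has appeared since. For points in the plane, geometric data structures bring Orlin's algorithm down to $\tilde O(n^2)$ time [1].

For polynomially bounded integer data, Chen et al. [7] solve minimum-cost flow in $m^{1+o(1)}$ time; see [12, 15] for recent alternatives. Their bound grows with the bit length of the data. For real capacities without costs, Dadush et al. [9] obtained faster algorithms on structured networks; Karczmarz and Pilarski [13] review the state of strongly polynomial maximum flow.

Our starting point is the semi-discrete OT algorithm of Agarwal, Raghvendra, Shirzadian, and Yao [2]. In each scale, it rounds and truncates the slacks of the current dual weights to small integers and leaves the masses unrounded. It then solves a *compressed* instance exactly, and uses only the dual solution of that instance to correct the weights. Their compression is geometric, and their number of scales depends on the desired accuracy.

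**Our contributions.** We show that this scheme can be made exact and strongly polynomial, with a compression that needs no geometry.

**Theorem 1.1.** *Given two discrete distributions on $n$ points in total, with arbitrary real masses and costs, an optimal transport plan can be computed by a strongly polynomial Las Vegas algorithm in $n^{2+o(1)}$ expected time.*

A general cost matrix has $\Theta(n^2)$ entries, so this determines the exponent of exact OT. Theorem 1.1 is the case $m'=0$ of the following result.

**Theorem 1.2.** *A minimum-cost flow with arbitrary real costs, capacities, and demands can be computed by a strongly polynomial Las Vegas algorithm in $n(n+m')^{1+o(1)}$ expected time.*

This improves Orlin's bound by a factor of $m/n$, up to subpolynomial terms. When all arcs are capacitated, it replaces $\tilde O(m^2)$ by $nm^{1+o(1)}$. We obtain no improvement when $m=n^{1+o(1)}$.

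The main idea is as follows. As the scale decreases, an arc becomes irrelevant once its slack at the optimum exceeds the scale. The order in which arcs drop out is unknown, but it is fixed in advance. Hence a random system of short paths to "hubs", of the kind used in distance oracles and dynamic spanners [4, 8, 19], changes only about $n$ times over all scales. Each path predicts the difference of two optimal dual weights.

Using $k$th order statistics of these predictions, we replace all but about $nk$ uncapacitated arcs by virtual arcs through the hubs. We prove that the compressed instance has the correct dual solution down to the scale at which the $k$th change occurs. A recursion on $k$ then solves about $n/k$ instances of size about $nk$, for each power of two $k$.

As in [2], each instance we actually solve has small integer costs and real masses. Section 3 derives the almost-linear time solver we need for them from the dynamic data structures of [6, 14].

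## 2 Computing an Exact Minimum-Cost Flow

We first describe an algorithm for the optimal dual weights and bound its running time. We then prove it correct and recover the flow. Lemmas 2.1–2.4 are proved in Appendix A.

Let $W=1+\sum_v|b_v|+\sum_{w_e<\infty}w_e$. Fix a basic optimal flow $f^*$; it satisfies $f^*_e<W$ for all $e$. Add a root $r$ with $b_r=0$, and arcs $(r,v)$ and $(v,r)$ of cost $1+\sum_e|c_e|$ for all $v$. From now on $n$ counts $r$, and $N=n+m'$ is assumed large.

Give the root arcs and the uncapacitated arcs capacity $U=2nW$, and call the formerly uncapacitated arcs *plain*. We still write $G$ for the result. The flow $f^*$ remains optimal, and every vertex has degree $O(N)$.

A *network* $H$ is any set of arcs on $V$, with costs and finite capacities, that includes the non-plain arcs of $G$. Its demands are $b$, and it is feasible because of the root arcs. In the residual graph of any feasible flow, every vertex is reachable from $r$: a nonempty set that avoids $r$ and is entered by no residual arc would have net inflow at least $U$.

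*Dual weights* are vectors $p\in\mathbb R^V$ with $p_r=0$, and $\|\cdot\|$ is the maximum norm. The *slack* of $e=(u,v)$ is $s_e(p)=c_e+p_u-p_v$, and the reverse residual arc has slack $-s_e(p)$. An arc of slack zero is *tight*. We call $p$ *$\varepsilon$-optimal* for $H$ if, for some feasible flow,

- **(O1)** every residual arc has slack at least $-\varepsilon$, and
- **(O2)** every vertex is reachable from $r$ along residual arcs of slack at most $\varepsilon$.

The distances from $r$ in the residual graph of any optimal flow are $0$-optimal. They form the pointwise largest optimal dual solution, which we denote by $y^H$.

**Lemma 2.1.** *If $p$ is $\varepsilon$-optimal for $H$, then $\|p-y^H\|\le n\varepsilon$. In particular, $y^H$ is the only $0$-optimal vector.*

The next lemma is the round-and-truncate step of [2], which goes back to [18], combined with a search for the right scale. It uses the solver of Section 3.

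**Lemma 2.2.** *Given a network $H$ with $M\le N^{O(1)}$ arcs, dual weights $p$, and a positive integer $Q\le N^{O(1)}$, a procedure $\mathrm{Refine}(H,p)$ runs in $M^{1+o(1)}$ time and, with probability at least $1-N^{-5}$, returns $(q,\theta)$ such that*
$$\|q-y^H\|\le\theta\le\|p-y^H\|/Q.$$

### 2.1 The Scaling Framework.

Let $y^*=y^G$. For a *scale* $\lambda\ge0$, let
$$E(\lambda)=\{e\in E:|s_e(y^*)|\le\lambda\}.$$
These sets form a chain that depends only on the input. By (O2), each of them connects $V$ when directions are ignored. Plain arcs have $s_e(y^*)\ge0$, since $f^*$ does not saturate them.

Set $a=\lceil\sqrt{\log_2N}\rceil$, $R=2a$, $L=\lceil10\cdot2^a\ln N\rceil$, and $Q=40nRN^{10}$.

The procedure $\mathrm{Solve}(k,H,\lambda)$ receives a power of two $k$, a network $H$, a constant-time membership test for $E(\lambda)$, and the *$k$-scaffold* of $E(\lambda)$, defined below. If $k=1$, it picks a spanning tree among the pointers of the scaffold and returns the dual weights that make this tree tight. Otherwise it sets $\lambda_1=\lambda$ and executes the following steps for $i=1,2$.

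- **(i)** *Compress:* Construct $H_i=\mathrm{Compress}(H,k/2)$ using the scaffold of $E(\lambda_i)$.
- **(ii)** *Recurse:* $p_i\leftarrow\mathrm{Solve}(k/2,H_i,\lambda_i)$.
- **(iii)** *Refine dual weights:* $(q_i,\theta_i)\leftarrow\mathrm{Refine}(H,p_i)$. If $\theta_i=0$, return $q_i$.
- **(iv)** *Lower the scale (only if $i=1$):* Set $\lambda_2=10j\theta_1$ for a uniformly random $j\in\{1,\dots,N^{10}\}$. Use $|s_e(q_1)|\le\lambda_2$ as the test for $E(\lambda_2)$, and update a private copy of the scaffold.

The procedure returns the $q_i$ with the smaller $\theta_i$.

The test in step (iv) may be wrong when $y^H$ is far from $y^*$. We therefore abort step (i), step (iv), or the base case if it exceeds the time and size bounds below or finds a required entry missing. The call then returns $q_1$ if it has been computed, and $0$ otherwise.

**The scaffold.** Fix independent, uniformly random orders of $V$ and $E$ for the whole execution. View $E(\lambda)$ as an undirected graph, and let $B_t(v)$ be the set of vertices within $t$ hops of $v$. A *slot* is a triple $(v,t,h)$ with $0\le t\le R$ such that the *hub* $h$ is among the first $L$ vertices of $B_t(v)$. If $x$ is a neighbor of $v$, then $B_{t-1}(x)\subseteq B_t(v)$. Hence, for a slot $(v,t,h)$ and a neighbor $x$ of $v$,
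$$h\in B_{t-1}(x)\iff(x,t-1,h)\text{ is a slot}.\tag{1}$$

Each slot $(v,t,h)$ has the following data.

- *Pointer, walk, and offset.* If $v=h$, the walk is empty. Otherwise, the pointer is the first arc of $E(\lambda)$ that joins $v$ to some $x$ with $h\in B_{t-1}(x)$, and the walk is this arc followed by the walk of $(x,t-1,h)$. The offset $o(v,t,h)$ is the cost of the walk traversed from $h$ to $v$, where backward arcs count negatively. If the walk lies in $E(\lambda')$, then
$$|o(v,t,h)-(y^*_v-y^*_h)|\le t\lambda'.\tag{2}$$
- *Samples.* A *feeder* is a plain arc $(x,v)\in E(\lambda)$ with $h\in B_{t-1}(x)$; slots with $t=0$ have none. Let $k$ be a power of two. The *$k$-cutoff* is the least power of two $\pi$ such that at least $2k$ feeders have rank at most $\pi$ in the order of $E$. If there are fewer than $2k$ feeders, the cutoff is $\infty$ and the slot is *$k$-poor*. The *$k$-sample* consists of the feeders whose rank is at most the cutoff.

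The $k$-scaffold stores all slots, pointers, and offsets, and the $k'$-samples for all $k'\le k$.

A *home* of a vertex $u$ is a pair $(t,h)$ such that $h$ is the first vertex of $B_t(u)$ and $(u,t+2,h)$ is a slot. In that case $(v,t+1,h)$ is a slot for every neighbor $v$ of $u$, because $h\in B_{t+1}(v)\subseteq B_{t+2}(u)$. Both $u$ and $v$ are then joined to $h$ by pointers. So the pointers connect $V$ whenever all vertices have homes.

Let $\lambda$ decrease through the chain of sets $E(\lambda)$. An *event* occurs each time a slot appears, disappears, changes its walk, or changes a cutoff. For $\lambda'\le\lambda$, let $T(\lambda,\lambda')$ be the number of events from $E(\lambda)$ down to $E(\lambda')$.

**Lemma 2.3.** *There is an explicit power of two $K$, with $n\le K\le nN^{o(1)}$, such that the following hold with probability at least $1-1/N$. For all $\lambda$, every vertex has a home and every $k$-sample has $O(k+\log N)$ arcs. Moreover, $T(\infty,0)<K$.*

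**Lemma 2.4.** *Assume the conclusions of Lemma 2.3. The $K$-scaffold of $E$ can be built in $nN^{1+o(1)}$ time. Given the $k$-scaffold of $E(\lambda)$ and a test for $E(\lambda')$, where $\lambda'\le\lambda$ and $T(\lambda,\lambda')<k$, the $k$-scaffold of $E(\lambda')$ can be computed in $kN^{1+o(1)}$ time.*

Our algorithm for $y^*$ is the single call $\mathrm{Solve}(K,G,\infty)$.

**Constructing a compressed instance.** Given the scaffold of $E(\lambda)$, the procedure $\mathrm{Compress}(H,k)$ does the following. The *virtual* arcs that it adds have capacity $U$, are not plain, and may be loops.

1. Delete the plain arcs of $H$ that are not in $E(\lambda)$.
2. For each slot $(v,t,h)$ that is not $k$-poor, let $\beta(v,t,h)$ be the $k$th smallest value of $o(x,t-1,h)+c_{xv}$ over the arcs $(x,v)$ of its $k$-sample. Add a virtual arc $(h,v)$ of cost $\beta(v,t,h)$.
3. For each vertex $u$, fix a home $(t,h)$. Consider the remaining plain arcs $(u,v)$ for which $(v,t+1,h)$ is not $k$-poor, and give each the value $c_{uv}-\beta(v,t+1,h)$. If there are at least $k$ of them, let $\alpha(u)$ be the $k$th smallest value, add a virtual arc $(u,h)$ of cost $\alpha(u)$, and delete those of value at least $\alpha(u)$.

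**Efficiency analysis.** There are $nN^{o(1)}$ slots. A plain arc that survives compression is either one of the fewer than $2k$ feeders of a $k$-poor slot, or one of the fewer than $k$ arcs left at its tail in step 3. Each of the $O(\log N)$ levels of recursion adds $nN^{o(1)}$ virtual arcs. Hence a call with parameter $k$ receives a network with at most $kN^{1+o(1)}$ arcs.

By Lemmas 2.2–2.4, we may allow such a call $kN^{1+o(1)}$ time, excluding recursion. There are at most $K/k$ calls with parameter $k$. The total time is therefore $KN^{1+o(1)}=nN^{1+o(1)}$.

### 2.2 Proof of Correctness.

We say that $H$ is *$\varepsilon$-faithful* if it is obtained from $G$ by deleting plain arcs and adding virtual arcs so that

- **(F1)** every virtual arc has slack at least $-\varepsilon$ at $y^*$, and
- **(F2)** every deleted arc $(u,v)$ that is tight at $y^*$ has a *bypass*: virtual arcs $(u,h)$ and $(h,v)$ of total cost at most $c_{uv}$.

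A flow in such a network need not correspond to a flow in $G$. Its dual solution is nevertheless accurate.

**Lemma 2.5.** *If $H$ is $\varepsilon$-faithful, then $\|y^H-y^*\|\le n\varepsilon$.*

*Proof.* The vector $y^*$ satisfies (O1) and (O2) in $G$ with the flow $f^*$ and no error. Every deleted arc that carries flow is tight, so we can move its flow to its bypass. Each virtual arc receives less than $2nW=U$ units, so it stays unsaturated.

The two slacks on a bypass sum to at most $0$, so by (F1) both lie in $[-\varepsilon,\varepsilon]$. Virtual arcs on no bypass carry no flow. Thus (O1) holds in $H$. A tight residual arc that came from a deleted arc is replaced by two residual arcs of slack at most $\varepsilon$, so (O2) holds as well. Apply Lemma 2.1. ∎

The next lemma is the heart of the analysis.

**Lemma 2.6.** *Suppose that $\mathrm{Compress}(H,k)$ uses the scaffold of $E(\lambda)$, and that $T(\lambda,\lambda')<k$. Then every virtual arc it adds has slack at least $-R\lambda'$ at $y^*$. Consequently, if $H$ is $\varepsilon$-faithful, the output is $\max\{\varepsilon,R\lambda'\}$-faithful.*

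*Proof.* Call a slot of $E(\lambda)$ *stable* if it has no event between $\lambda$ and $\lambda'$. Fewer than $k$ slots are unstable. The walk of a stable slot lies in $E(\lambda')$, so (2) applies to it.

Consider the arc $(h,v)$ added for the slot $(v,t,h)$. Its slack $\sigma(v,t,h)=\beta(v,t,h)+y^*_h-y^*_v$ is the $k$th smallest of the numbers
$$s_{xv}(y^*)+\big[o(x,t-1,h)-(y^*_x-y^*_h)\big]\tag{3}$$
over the sampled arcs $(x,v)$. The first term is nonnegative. The bracket has absolute value at most $(R-1)\lambda'$ when $(x,t-1,h)$ is stable. The sampled arcs have distinct tails, so fewer than $k$ of the numbers (3) are below $-R\lambda'$. Hence $\sigma(v,t,h)\ge-R\lambda'$.

Suppose in addition that $(v,t,h)$ is stable. Its cutoff does not change, so at least $2k$ sampled arcs lie in $E(\lambda')$. For more than $k$ of them the slot $(x,t-1,h)$ is stable, and then (3) is at most $R\lambda'$. Hence
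$$\sigma(v,t,h)\le R\lambda'\quad\text{if }(v,t,h)\text{ is stable}.\tag{4}$$

Now consider an arc $(u,h)$ added in step 3. Its slack is the $k$th smallest of the numbers
$$s_{uv}(y^*)-\sigma(v,t+1,h)$$
over a set of plain arcs with distinct heads. By (4), fewer than $k$ of these are below $-R\lambda'$. This proves the first claim.

Finally, the arcs deleted in step 1 are not tight, those deleted in step 3 have bypasses, and virtual arcs are never deleted. So (F2) is preserved. ∎

**Correctness of the tests.** Suppose that $\|q_1-y^*\|\le2\theta_1$ in step (iv). The test can misclassify $e$ only if $|s_e(y^*)|$ is within $4\theta_1$ of $\lambda_2$, which happens for at most one $j$. So the test is correct for all arcs with probability $1-O(N^{-8})$.

There are at most $N^2$ calls. With probability $1-O(1/N)$, therefore, all such tests are correct, all calls to Refine succeed, and the conclusions of Lemma 2.3 hold. We assume this from now on.

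Let $\mathrm{next}_k(\lambda)$ be the least $\lambda'\in[0,\lambda]$ with $T(\lambda,\lambda')<k$.

**Lemma 2.7.** *Suppose that $\mathrm{Solve}(k,H,\lambda)$ receives a correct test and scaffold, and that $H$ is $R\mu$-faithful for some $\mu\ge\mathrm{next}_k(\lambda)$. Then its output $q$ satisfies $\|q-y^*\|\le2nR\mu$.*

*Proof.* We use induction on $k$. If $k=1$, every pointer lies in $E(\mathrm{next}_1(\lambda))\subseteq E(\mu)$, so $\|q-y^*\|\le n\mu$.

Let $k\ge2$. By Lemma 2.5, $\|y^H-y^*\|\le nR\mu$. The guarantee $\|q_i-y^H\|\le\theta_i$ holds whatever $p_i$ is. It therefore suffices to show that some computed $\theta_i$ is at most $nR\mu$.

Set $\mu_1=\max\{\mu,\mathrm{next}_{k/2}(\lambda)\}$. By Lemma 2.6, $H_1$ is $R\mu_1$-faithful. By induction, $\|p_1-y^*\|\le2nR\mu_1$, and hence
$$\theta_1\le3nR\mu_1/Q.\tag{5}$$

If $\theta_1\le nR\mu$ we are done, so assume $\theta_1>nR\mu$. Then (5) forces $\mu_1=\mathrm{next}_{k/2}(\lambda)>\mu$. Also $\|q_1-y^*\|\le2\theta_1$, so the test for $E(\lambda_2)$ is correct. By (5) and the choice of $Q$,
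$$\mathrm{next}_k(\lambda)\le\mu<\lambda_2\le10N^{10}\theta_1<\mathrm{next}_{k/2}(\lambda).$$
Thus $k/2\le T(\lambda,\lambda_2)<k$. By the upper bound and Lemma 2.4, step (iv) is not aborted. By the lower bound,
$$T(\lambda_2,\mathrm{next}_k(\lambda))=T(\lambda,\mathrm{next}_k(\lambda))-T(\lambda,\lambda_2)<k/2.$$

So $\mathrm{next}_{k/2}(\lambda_2)\le\mu$, and $H_2$ is $R\mu$-faithful by Lemma 2.6. Induction gives $\|p_2-y^*\|\le2nR\mu$, and therefore $\theta_2\le3nR\mu/Q\le nR\mu$. ∎

The network $G$ is $0$-faithful and $\mathrm{next}_K(\infty)=0$. Hence $\mathrm{Solve}(K,G,\infty)$ returns $y^*$ exactly.

### 2.3 Computing an Optimal Flow.

Fix each input arc of positive slack at flow $0$ and each input arc of negative slack at its capacity, and adjust the demands. The tight input arcs form a feasible instance. Any feasible flow for it completes the fixed values to an optimal flow.

Give the $i$th tight arc the cost $2^i$ and compute optimal dual weights for this second instance. No cycle of its arcs has signed cost zero, so those that are tight form a forest. Complementary slackness determines the flow off this forest, and the demands determine the flow on it.

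Finally, we check feasibility and complementary slackness in the original instance, and restart if the check fails. The expected number of attempts is $O(1)$. Together with the bound on number sizes in Section 3.3, this proves Theorem 1.2.

## 3 A Dual Solver for Small Integer Costs

This section supplies the subroutine used by Refine. We include its proof because we know of no published statement that covers real capacities.

**Proposition 3.1.** *Let $A$ be a constant, and let $H$ be a network with $M$ arcs, real capacities and demands, and integer costs of absolute value at most $M^A$. Then $y^H$ can be computed in $M^{1+o(1)}$ time with probability at least $1-M^{-A}$.*

We use a barrier potential and freeze arcs whose flow becomes large, as Chen et al. [6] do for strongly connected components. The real demands enter only through the probabilities of random augmentations.

For edge lengths $\ell$, write $\|\Delta\|_\ell=\sum_e\ell_e|\Delta_e|$. Flows in this section may traverse edges in either direction. Lengths and gradients have $O(\log M)$ bits, and update sequences have polynomial length. We need two data structures, and we let $\gamma=M^{o(1)}$, $\gamma\ge 1$, be a common bound on their losses.

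**The cycle solver** ([6, Section 3]). This is their deterministic dynamic min-ratio cycle structure, together with the link-cut trees that maintain its flow. In their Definition 3.7, we take quality $\rho$, step size $\rho\eta$, and accuracy $\eta$, where $\rho,\eta\in[1/M,1]$. It maintains a circulation $\varphi$ in a graph with lengths $\ell$ and gradients $g$, under the following operations.

- *Set* inserts an edge $e$ or changes $\ell_e$ and $g_e$, and reports $\varphi_e$.
- *Step* either adds to $\varphi$ a circulation $\Delta$ with $g\cdot\Delta=-\rho\eta$ and $\|\Delta\|_\ell\le\eta$, or certifies that $|g\cdot\Delta|\le\gamma\rho\|\Delta\|_\ell$ for every circulation $\Delta$.

Each Step reports the flow on at most $\gamma$ edges, amortized, so that every $\varphi_e$ stays within $\eta/\ell_e$ of its last report. Initialization takes $\gamma M$ time, and each operation takes amortized time $\gamma$.

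**The demand sampler.** Let $\mathrm{OPT}_\ell(b)$ be the least value of $\|\Delta\|_\ell$ over flows with net inflow $b$. The following lemma is proved in Appendix B.

**Lemma 3.2.** *Consider a connected graph with $O(M)$ edges and real demands $b$ that sum to zero. Each update changes one length or moves demand between two vertices. One can deterministically maintain tuples $(u_j,v_j,\omega_j,d_j)$, with $\omega_j>0$ and $\mathrm{dist}_\ell(u_j,v_j)\le d_j$, such that*
$$\sum_j\omega_j(\mathbf 1_{v_j}-\mathbf 1_{u_j})=b,\qquad\Lambda:=\sum_j\omega_jd_j\le\gamma\,\mathrm{OPT}_\ell(b).$$
*Initialization takes $\gamma M$ time and each update takes amortized time $\gamma$. An index $j$ can be sampled with probability $\omega_jd_j/\Lambda$ in expected polylogarithmic time.*

### 3.1 Algorithm.

Discard loops. Replace each arc $e=(u,v)$ by a new vertex $e$ of demand $w_e$ and uncapacitated arcs $(u,e)$ and $(v,e)$ of costs $c_e$ and $0$, and decrease $b_v$ by $w_e$. The optimal dual solutions of the new instance are those of $H$, extended by $y_e=\min\{y_u+c_e,y_v\}$.

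In this section, $M$, $c$, and $b$ now refer to the new instance, $f^*$ is an optimal flow for it, and $y^*$ is its largest optimal dual solution. The slacks $x_e=s_e(y^*)$ are integers in $[0,X]$ for a known $X=M^{O(1)}$ with $X\ge1$. Set
$$Z=M^{A+2},\qquad\rho=\frac1{100\gamma^3},\qquad\eta=\frac\rho{20}.$$

We maintain a set $F$ of *frozen* arcs, initially empty. Each other arc has a value $z_e>0$, initially $1/X$.

- An unfrozen arc has a length with $|\ell_ez_e-1|\le3\eta$ and gradient $g_e=c_e-\ell_e$.
- A frozen arc has length $1/(2MZ)$ and gradient $g_e=c_e$.

Let $\hat b$ be obtained from $b$ by moving the demand of each connected component of $F$ to one of its vertices. We maintain a demand sampler for $\hat b$ and two cycle solvers, all with lengths $\ell$. The first solver has gradients $g$ and parameters $(\rho,\eta)$. The second has zero gradients and parameters $(1/(3\gamma),\eta)$. Any flow that either solver adds to an unfrozen arc $e$ is implicitly added to $z_e$.

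While $\hat b\ne0$, we repeat the following steps.

- **(i)** *Cycle step:* Call Step on the first solver. If it adds a circulation, go to (iii).
- **(ii)** *Demand step:* Sample $j$. Insert the edge $(v_j,u_j)$ into the second solver with length $d_j$ and gradient $-d_j$, and call Step. Then *retire* this edge by setting its gradient to $0$ and its length to $3XM/\rho$.
- **(iii)** *Refresh:* For each unfrozen arc $e$ reported by a Step, read $z_e$ from both solvers. If $z_e\ge Z/2$, freeze $e$. Otherwise set $z_e\leftarrow\max\{z_e,1/X\}$ and choose $\ell_e$ with $|\ell_ez_e-1|\le\eta$. Update all three structures.

The reporting guarantee keeps $|\ell_ez_e-1|\le3\eta$ at the start of every iteration. Unfrozen arcs always satisfy $0<z_e\le Z$ and $1/Z\le\ell_e\le2X$.

When $\hat b=0$, we add the reverse of every frozen arc with negated cost, and return the distances from $r$. The costs are polynomially bounded integers, so this takes near-linear time [5].

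### 3.2 Proof of Correctness.

Suppose that every frozen arc has $x_e=0$ at termination. Each component of $F$ has total demand zero, so the dual objective $b\cdot y$ is constant over all $y$ that make $F$ tight. One such vector is $y^*$. All feasible ones are therefore optimal, and the largest of them, which the algorithm returns, is $y^*$.

To control both the freezing and the number of iterations, define
$$\Psi=\sum_{e\notin F}\big(x_ez_e+\ln(Z/z_e)\big).$$
Every term is nonnegative, and the initial value is $\Psi_0=O(M\log M)$. Step (iii) cannot increase $\Psi$, because $x_ez-\ln z$ is nonincreasing for $z\le1/X$.

**Lemma 3.3.** *If all frozen arcs have $x_e=0$, then steps (i) and (ii) decrease $\Psi$ by at least $\rho\eta/2$ in conditional expectation.*

*Proof.* For $e=(u,v)$, let $g^*_e=g_e+y^*_u-y^*_v$. This equals $x_e-\ell_e$ off $F$ and $0$ on $F$. The vectors $g^*$ and $g$ have the same inner product with every circulation.

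Let $\Delta$ be the flow added to the arcs of the instance, so $\|\Delta\|_\ell\le\eta$. The ratios $r_e=\Delta_e/z_e$ satisfy $\sum_{e\notin F}|r_e|\le2\eta$. Using $-\ln(1+r_e)\le-r_e+r_e^2$, the change in $\Psi$ is at most
$$g^*\cdot\Delta+\sum_{e\notin F}\big(|r_e|\,|\ell_ez_e-1|+r_e^2\big)\le g^*\cdot\Delta+10\eta^2=g^*\cdot\Delta+\rho\eta/2.$$
It remains to show that $\mathbb E[g^*\cdot\Delta]\le-\rho\eta$. For a cycle step this is immediate.

For a demand step, let $S=\sum_{e\notin F}f^*_e$ and $\Gamma=\sum_{e\notin F}\ell_ef^*_e\ge S/Z$. The restriction of $f^*$ to unfrozen arcs has the same net inflow as $\hat b$ on each component of $F$, and $\|\hat b\|_1\le2S$. By sending at most $2S$ units along paths in $F$, we extend this restriction to a flow $f^\circ$ with net inflow $\hat b$. Then
$$\|f^\circ\|_\ell\le2\Gamma,\qquad\Lambda\le2\gamma\Gamma,\qquad g^*\cdot f^\circ=-\Gamma,$$
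where the last identity uses $x_ef^*_e=0$.

The inserted edge closes a cycle of gradient $-d_j$ and length at most $2d_j$. So the second solver cannot certify, and it sends exactly $\eta/(3\gamma d_j)$ units from $u_j$ to $v_j$. At most $\rho\eta/(3XM)$ units in total lie on retired edges. Rerouting them along simple paths gives a flow $\chi$ with $\|\chi\|_\ell\le\eta$ and $|g^*\cdot\chi|\le\rho\eta$.

The flow $\bar\Delta=\mathbb E[\Delta+\chi]$ has net inflow $\tau\hat b$, where $\tau=\eta/(3\gamma\Lambda)$. Note that $\tau\Gamma\ge\eta/(6\gamma^2)$. Applying the certificate of the first solver to the circulation $\bar\Delta-\tau f^\circ$ gives
$$\mathbb E[g^*\cdot\Delta]\le-\tau\Gamma+\gamma\rho(2\eta+2\tau\Gamma)+\rho\eta\le-\frac\eta{12\gamma^2}+\frac{3\eta}{100\gamma^2}\le-\rho\eta.\qquad∎$$

### 3.3 Efficiency analysis.

Stop the process when it terminates or when $\Psi\ge Z/2$. Before that time no arc with $x_e\ge1$ can be frozen, so the stopped process is a nonnegative supermartingale. It reaches $Z/2$ with probability at most $2\Psi_0/Z$. Its expected number of iterations is at most $2\Psi_0/(\rho\eta)=M^{1+o(1)}$, and each iteration takes amortized time $M^{o(1)}$.

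We abandon a run after four times its expected running time, and make $O(\log M)$ attempts. This proves Proposition 3.1.

**Sizes of numbers.** The cycle solvers receive only $O(\log M)$-bit numbers. The demand sampler applies a composition of at most $\log M$ linear maps, with rational coefficients of polynomial size, to sums of demands and capacities.

In Section 2, virtual costs and the outputs of base cases are short signed sums of input costs. Each output then passes through $O(\log N)$ calls to Refine. Each call adds $O(\log N)$ bits to its coefficients as a linear form in the costs. Thus all numbers have polynomial size on rational input.

## A Missing Proofs of Section 2

**Proof of Lemma 2.1.** Let $f$ witness the $\varepsilon$-optimality of $p$, and let $f'$ witness the $0$-optimality of $y=y^H$. Since $y_r=p_r$, it suffices to show that consecutive sorted values of $y-p$ differ by at most $\varepsilon$.

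Suppose there is a larger gap, and let $S$ be the set of vertices above it. An arc $e$ leaving $S$ has $s_e(y)>s_e(p)+\varepsilon$. If $f'_e>f_e$, then (O1) gives $s_e(y)\le0$ and $s_e(p)\ge-\varepsilon$, which is impossible. So $f'\le f$ on arcs leaving $S$, and similarly $f'\ge f$ on arcs entering $S$. Both flows have the same net inflow to $S$, so they agree on the cut and have the same residual arcs across it.

If $r\in S$, then (O2) for $y$ gives a residual arc leaving $S$ that is tight at $y$. Its slack at $p$ is below $-\varepsilon$. If $r\notin S$, then (O2) for $p$ gives a residual arc entering $S$ with slack at most $\varepsilon$ at $p$. Its slack at $y$ is negative. Both cases contradict (O1). ∎

**Proof of Lemma 2.2.** Replacing $c_e$ by $s_e(p)$ translates $y^H$ by $-p$, so assume $p=0$. Let $D=\|y^H\|$. Whether a vector is $0$-optimal depends only on the signs of its slacks. We can thus test whether $D=0$ by applying Proposition 3.1 to the costs $\mathrm{sign}(c_e)$. If $D=0$, we return $(p,0)$.

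Otherwise, for $\varepsilon>0$, let $\delta=\varepsilon/(2nQ)$. Round the costs down to multiples of $\delta$, and let $y'$ be the $0$-optimal vector for the rounded costs. Lemma 2.1 gives $\|y'-y^H\|\le n\delta$.

Next truncate the rounded costs to $[-5n\varepsilon,5n\varepsilon]$, and let $q(\varepsilon)$ be the resulting $0$-optimal vector. In units of $\delta$, these costs are integers of absolute value at most $10n^2Q$. Each is found by binary search, and Proposition 3.1 computes $q(\varepsilon)$.

At a vector of norm at most $2n\varepsilon$, truncation changes the sign of no slack. So if either $y'$ or $q(\varepsilon)$ has norm at most $2n\varepsilon$, the two are equal. Say that $\varepsilon$ *passes* if $\|q(\varepsilon)\|\le2n\varepsilon$. Every $\varepsilon\ge D/n$ passes, and every passing $\varepsilon$ satisfies $\|q(\varepsilon)-y^H\|\le\varepsilon/(2Q)$.

The arcs that are tight at $y^H$ connect $V$, so one of them satisfies $D/n\le|c_e|\le2D$. In particular, the largest $|c_e|$ passes. Binary search over the distinct positive values $|c_e|$ finds a passing value $\varepsilon$ whose predecessor fails or does not exist. Then $\varepsilon\le2D$, and we return $q(\varepsilon)$ and $\theta=\varepsilon/(2Q)$.

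We made $O(\log M)$ calls to Proposition 3.1, and $M\ge N$, which gives the bounds on time and probability. ∎

**Proof of Lemma 2.3.** There are $O(N^2)$ sets $E(\lambda)$, and they are independent of the two random orders. So union bounds over scales, vertices, and triples cost only a polynomial factor.

*Homes.* Fix $\lambda$ and $u$. Since $2^{a^2}\ge n$, some even $t\le R-2$ satisfies $|B_{t+2}(u)|\le2^a|B_t(u)|$. The first $L$ vertices of $B_{t+2}(u)$ all miss $B_t(u)$ with probability at most $(1-2^{-a})^L\le N^{-10}$. Otherwise $u$ has a home.

*Samples.* Fix $\lambda$ and a triple $(v,t,h)$. The number of feeders of rank at most $\pi$ is hypergeometric, and its mean at most doubles when $\pi$ doubles. By Chernoff bounds, the following holds with high probability for all $\pi$ and $k$: if this number is below $2k$ at $\pi/2$, then it is $O(k+\log N)$ at $\pi$.

*Events.* Consider a fixed decreasing chain of sets of polynomial size, and a random order of their elements. List the elements in reverse order of departure from the chain. The $i$th listed element can be among the first $L'$ of some set in the chain only if it is among the first $L'$ of the first $i$ listed elements. These conditions are independent and have probabilities $\min\{1,L'/i\}$. So with high probability only $O(L'\log N)$ elements are ever among the first $L'$.

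Apply this with $L'=L$ to each ball. It shows that only $O(nRL\log N)$ slots ever exist. A hub keeps its slot until it leaves the ball, so each slot appears and disappears at most once.

Now apply it with $L'=1$ to the arcs eligible to be the pointer of a fixed triple. Each pointer takes $O(\log N)$ values, each on an interval of scales. By induction on $t$, the walk of a slot $(v,t,h)$ changes at most $(O(\log N))^t$ times. Finally, cutoffs only increase, so each slot has $O(\log^2N)$ cutoff changes. Altogether,
$$T(\infty,0)\le n\,2^{O(\sqrt{\log N}\log\log N)}.\qquad∎$$

**Proof of Lemma 2.4.** We process $t=0,1,\dots,R$ in order. The hubs of $(v,t)$ are the first $L$ vertices among $v$ and the hubs of $(x,t-1)$ over all neighbors $x$ of $v$. By (1), all data of $(v,t)$ can thus be computed from scratch in $N^{1+o(1)}$ time, by scanning and testing the $O(N)$ arcs of $G$ at $v$. This proves the first claim.

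For an update, say that a pointer or sampled arc of $(v,t,h)$, with other endpoint $x$, *survives* if it lies in $E(\lambda')$ and $(x,t-1,h)$ is a slot at scale $\lambda'$.

Suppose that all pointers of $(v,t)$ survive, and that every stored $k'$-sample with a finite cutoff has at least $2k'$ survivors. Balls and eligible sets only shrink, so the hubs, pointers, and stored cutoffs of $(v,t)$ are unchanged. We keep the surviving sampled arcs and recompute each offset from its pointer.

Otherwise, by (1), some slot of $(v,t)$ has had an event, and we recompute $(v,t)$ from scratch. This happens fewer than $k$ times. All survival checks together take $nkN^{o(1)}$ time. ∎

## B Missing Details of Section 3

All graphs here are undirected, with lengths scaled to lie in $[1,M^{O(1)}]$. We use two published results.

**Vertex sparsifiers** ([14, Theorems 1.1 and 3.1]). Let $\mathcal G$ be a graph of size $O(M)$ and maximum degree $3$, subject to insertions and deletions of edges and of terminals. For some $\gamma_0=\exp(O(\log^{20/21}M\log\log M))$, a deterministic algorithm explicitly maintains a graph $\mathcal H$ on a subset of the vertices that contains the terminal set $\mathcal T$. The size of $\mathcal H$ is at most $\gamma_0(|\mathcal T|+1)$. Distances in $\mathcal H$ are at least those in $\mathcal G$, and between terminals they are at most $\gamma_0$ times larger. Initialization takes $O(\gamma_0M)$ time and each update takes $\gamma_0$ time.

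**Neighborhood covers** ([3]). Given a graph and a radius $r$, one can deterministically compute in near-linear time a family of rooted subtrees of depth at most $\xi r$, where $\xi=\mathrm{polylog}\,M$. Each vertex lies in at most $\xi$ of these trees, and each ball of radius $r$ is contained in one of them.

### B.1 A Sparse Routing Scheme.

The next lemma is the oblivious routing of Rozhoň et al. [17], with its paths cut into canonical pieces.

**Lemma B.1.** *Given a graph, one can compute in near-linear time an implicit family $\mathcal P$ of oriented paths and vectors $\Phi(v)\in\mathbb Q^{\mathcal P}$ with the following properties, where $\kappa=\mathrm{polylog}\,M$.*

1. *Each edge lies on at most $\kappa$ paths, which can be listed in polylogarithmic time. Each $\Phi(v)$ has at most $\kappa$ nonzero entries.*
2. *Viewed as a flow, $\Phi(v)$ sends one unit from $v$ to a fixed vertex of its component.*
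3. *Every edge $uv$ satisfies $\sum_P\ell(P)\,|\Phi(u)_P-\Phi(v)_P|\le\kappa\ell_{uv}$.*

*Proof.* Assume the graph is connected. Take covers at the radii $r_j=(2\xi)^j/2$ for $0\le j\le J=O(\log M)$. Use singletons for $j=0$ and one shortest-path tree for $j=J$. For a tree $C$ of level $j$, set
$$\psi_C(v)=\max\big\{0,\ \min\{r_j,\mathrm{dist}(v,V\setminus C)\}-r_j/2\big\}.$$
These functions are $1$-Lipschitz. At each vertex, at most $\xi$ of those of level $j$ are nonzero, and their sum is at least $r_j/2$. Normalizing them gives probability vectors $\pi^j(v)$ with $\|\pi^j(u)-\pi^j(v)\|_1\le8\xi\ell_{uv}/r_j$ for every edge $uv$.

If $\pi^j_C(v)\pi^{j+1}_{C'}(v)>0$, then the root of $C$ is within $\xi r_j=r_{j+1}/2$ of $v$, and so lies in $C'$. Let $\Phi(v)$ send $\pi^j_C(v)\pi^{j+1}_{C'}(v)$ units along $C'$ from the root of $C$ to the root of $C'$. This gives property 2.

Each such path has length at most $2\xi^2r_j$, and the product distributions at $u$ and $v$ differ by at most $16\xi\ell_{uv}/r_j$. Summing over $j$ gives property 3.

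Finally, let $\mathcal P$ consist of the dyadic subintervals of the heavy paths of all the trees. Every path to a root splits into $O(\log^2M)$ of them, and every edge lies in $O(\log M)$ of them per tree. This gives property 1. ∎

### B.2 Maintaining the Demand Sampler.

**Proof of Lemma 3.2.** Replace each vertex by a path of sufficiently short edges, so that the degree is at most $3$ and distances grow by at most a constant factor. Tuples for the new graph map back to tuples for the original one, and those whose endpoints coincide are dropped. Let $n_0=O(M)$ be the new number of vertices, and set $D=\lceil\log^{1/50}M\rceil$ and $n_i=n_0^{1-i/D}$.

*Levels.* Level $i\in\{0,\dots,D-1\}$ has a demand vector $b^i$, with $b^0=b$. It also has its own vertex sparsifier $\mathcal H_i$ of the graph, whose terminals include the support of $b^i$.

To *rebuild* level $i$, reset its terminals to this support and apply Lemma B.1 to a snapshot of $\mathcal H_i$. Compute the path flow $h^i=-\sum_vb^i_v\Phi(v)$, which has net inflow $b^i$, and declare all its paths *clean*.

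Afterwards, a vertex is *touched* when its entry of $b^i$ changes or an edge at it is inserted into $\mathcal H_i$. A path $P$ stops being clean when one of its edges is deleted, or when a snapshot vertex $v$ with $\Phi(v)_P\ne0$ is touched. We define $b^{i+1}$ as $b^i$ minus the net inflow of the clean part of $h^i$.

After each update, we propagate the changes through the levels. We then find the least $i\ge1$, if any, such that $b^i$ has had at least $n_i$ entry changes since level $i-1$ was rebuilt. We rebuild level $i-1$ and all deeper levels, whose demands become zero. So between updates $b^i$ has at most $n_i$ nonzero entries, and $b^D=0$.

The tuples are the endpoints, flow values, and lengths of the clean paths with nonzero flow, oriented along that flow. Their net inflow is $b^0-b^D=b$. A clean path is still present in $\mathcal H_i$, so its length is at least the distance between its endpoints.

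*Quality.* The current $\mathcal H_i$ has a flow with net inflow $b^i$ and length at most $\gamma_0\mathrm{OPT}_\ell(b^i)$. Let $\zeta$ be its restriction to the snapshot edges that have not been deleted. The net inflow of $\zeta$ differs from the demand at the last rebuild only at touched vertices. Hence every clean path $P$ satisfies
$$h^i_P=\sum_{uv}\zeta_{uv}\big(\Phi(u)_P-\Phi(v)_P\big).$$

By property 3, the clean paths of level $i$ contribute at most $\kappa\gamma_0\mathrm{OPT}_\ell(b^i)$ to $\Lambda$. It follows that $\mathrm{OPT}_\ell(b^{i+1})\le(1+\kappa\gamma_0)\mathrm{OPT}_\ell(b^i)$, and so
$$\Lambda\le(1+\kappa\gamma_0)^D\,\mathrm{OPT}_\ell(b)=M^{o(1)}\,\mathrm{OPT}_\ell(b).$$

*Time.* Suppose there are $I$ updates, and let $I_i$ count the entry changes of $b^i$ other than resets to zero. Charging each terminal deletion to its insertion, $\mathcal H_i$ undergoes $O(\gamma_0(I+I_i))$ changes between rebuilds. By property 1, $I_{i+1}=O(\kappa\gamma_0(I+I_i))$. Thus $I_i\le(O(\kappa\gamma_0))^{D}I=IM^{o(1)}$.

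Level $i$ starts a rebuild at most $I_{i+1}/n_{i+1}$ times, each at an amortized cost of $n_iM^{o(1)}$. Since $n_i/n_{i+1}=M^{o(1)}$, the total time is $(M+I)M^{o(1)}$.

For sampling, we keep the products $\omega_jd_j$ in a balanced tree of partial sums. We compare them with a uniform point of $[0,\Lambda]$ whose random bits are generated as needed. ∎
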